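\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\V{\mathcal V}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[]{Proof of the minimality of regular polytopes for the moment of inertia in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, each regular polytope has the least moment of inertia among convex polytopes of the same volume and combinatorial type. Equivalently, it minimizes the isotropic constant in its type. In dimension three the competitors may be arbitrary convex polyhedra, with at most $6$ or $12$ faces for the cube and the dodecahedron, and with at most $6$ or $12$ vertices for the octahedron and the icosahedron. These results follow from a sharp lower bound for the isotropic constant of any convex polytope in terms of its numbers of chains of faces. The proof combines a decomposition based on the centroids of the faces, an expression of the numbers of chains by Gaussian integrals, and a positivity property of the fundamental simplex of a regular polytope.
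\end{abstract}
\maketitle

\section{Introduction and statement of the result}

Ever since Steiner asked whether each Platonic solid has the least surface area among the polyhedra of its type and volume, the regular polytopes have been the natural candidates in discrete isoperimetric problems (see \cite{FT,Fl}). P\'olya and Szeg\H o \cite{PS} studied such problems for the main functionals of mathematical physics, among them the polar moment of inertia.

Given a convex body $K\subset\R^d$ with centroid $g$, we set
$$
I(K):=\frac1{|K|}\int_K|x-g|^2\,dx,\qquad J(K):=\frac{I(K)}{d\,|K|^{2/d}}\,.
$$
The scale invariant quantity $J$ is the normalized second moment of quantization theory \cite{Ge,CS}. Its minimum over the affine images of $K$ is $L_K^2$, where $L_K$ is the \emph{isotropic constant} \cite{BGVV}. A regular polytope $\Pi$ has a scalar inertia matrix, so that $L_\Pi^2=J(\Pi)$. The purpose of this paper is to solve Steiner's problem for $J$ and $L$, for all regular polytopes in all dimensions.

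Let us first recall what is known. Among convex bodies, $J$ is minimal for balls. In the plane, the regular $n$-gon minimizes $J$ among $n$-gons, by the moment theorem of Fejes T\'oth \cite{FT}. The planar problem is now also settled for the logarithmic capacity \cite{SZ}, and for the torsional rigidity and the first Dirichlet eigenvalue \cite{Wa,BBF,Li}. In higher dimension, Steiner symmetrization applies to the simplex and to the octahedron within its type, but in general it does not preserve the type. The values of $J$ at the regular polytopes were computed by Conway and Sloane \cite{CS}. Work on the isotropic constant of polytopes has mostly concerned upper bounds and maximizers, see e.g.\ \cite{BGVV,Ra}. For the first Dirichlet eigenvalue we mention the numerical study \cite{DL} and the local optimality of the cube \cite{OV}. To the best of our knowledge, the global minimality of $J$ was open for the cube in dimension $d\ge3$, the dodecahedron, the icosahedron, the $24$-cell, the $120$-cell and the $600$-cell.

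Since all simplices are affinely equivalent, we fix once and for all a regular polytope $\Pi\subset\R^d$, $d\geq2$, which is not a simplex. We let $m$ be the largest integer such that the $m$-faces of $\Pi$ are simplices. By the classification of regular polytopes \cite{Co}, we have
\begin{itemize}
\item $m=d-1$ for polygons, cross-polytopes, the icosahedron and the $600$-cell;
\item $m=2$ for the $24$-cell;
\item $m=1$ for cubes, the dodecahedron and the $120$-cell.
\end{itemize}

\begin{definition}\label{d:chains}
Let $P\subset\R^d$ be a convex $d$-polytope whose $m$-skeleton is subdivided into a simplicial complex. For $m\le k\le d$, a \emph{$k$-chain} of $P$ is a sequence
$$F_k\subset F_{k+1}\subset\dots\subset F_d=P,$$
where $F_j$ is a $j$-face of $P$ if $j>m$, and $F_m$ is an $m$-simplex of the complex. We denote by $N_k(P)$ the number of $k$-chains, the complex being chosen so that $N_m(P)$ is minimal. In particular $N_d(P)=1$, and no subdivision is made if the $m$-faces of $P$ are simplices.
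\end{definition}

Our main result is the following.

\begin{theorem}\label{t:main}
There exist exponents $\theta_m,\dots,\theta_{d-1}>0$, depending only on $\Pi$, such that every convex $d$-polytope $P$ satisfies
\begin{equation}\label{f:main}
\Big(\frac{L_\Pi}{L_P}\Big)^d\le\prod_{k=m}^{d-1}\Big(\frac{N_k(P)}{N_k(\Pi)}\Big)^{\theta_k}.
\end{equation}
Equality holds if and only if $P$ is an affine image of $\Pi$.
\end{theorem}

\begin{corollary}\label{c:main}
In each of the following cases we have $L_P\ge L_\Pi$, with equality only if $P$ is an affine image of $\Pi$, and $J(P)\ge J(\Pi)$, with equality only if $P$ is similar to $\Pi$:
\begin{itemize}
\item[(i)] $P$ is combinatorially equivalent to $\Pi$;
\item[(ii)] $d=3$, $\Pi$ is the cube (the dodecahedron), and $P$ has at most $6$ (at most $12$) faces;
\item[(iii)] $d=3$, $\Pi$ is the octahedron (the icosahedron), and $P$ has at most $6$ (at most $12$) vertices;
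\item[(iv)] $\Pi$ is a cross-polytope or the $600$-cell, and $P$ is simplicial with no more facets than $\Pi$;
\item[(v)] $\Pi$ is a cube or the $120$-cell, and $P$ is simple with no more faces than $\Pi$ in each dimension.
\end{itemize}
\end{corollary}

For instance, every combinatorial cube, in any dimension, has isotropic constant at least $1/\sqrt{12}$. The mean square volume of the simplex spanned by $d+1$ independent uniform points of $P$ equals $\frac{d+1}{d!}L_P^{2d}|P|^2$. Hence, in the classes above, $\Pi$ also solves the quadratic version of Sylvester's problem. We point out two limits of the result: for $d\ge4$ it does not cover all polytopes with at most $2d$ facets, and it says nothing about the analogous problems for the torsional rigidity or the first eigenvalue.

Cutting a polytope into simplices indexed by chains of faces, and comparing them with the simplices of a regular configuration, is a method due to Fejes T\'oth \cite{FT} and Rogers \cite{Ro}. The use of Gaussian integrals for solid angles is also classical \cite{Ro}. The method usually starts from nearest points or feet of perpendiculars, and requires the convexity of some explicit function of the angles. We proceed differently:
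\begin{itemize}
\item We build the simplices on the \emph{centroids} of the faces. The centroids along a random chain form a martingale, so the shear of the simplices disappears on average, for an arbitrary polytope (see Section \ref{s:cells}).
\item We write each $N_k(P)$ as a sum of Gaussian measures of cones. Jensen's inequality then replaces the convexity in the angles (see Section \ref{s:gauss}).
\item We show that the relevant second moments of the fundamental simplex of $\Pi$ are a combination, with \emph{positive} coefficients, of Gaussian second moments of these cones (see Section \ref{s:positive}). For cubes this is obtained in all dimensions at once, by solving a renewal equation.
\end{itemize}
Section \ref{s:summary} states these three results and deduces Theorem \ref{t:main} and Corollary \ref{c:main}. Their proofs are given in Sections \ref{s:proof1} and \ref{s:proof2}.

\section{Summary of the proof of Theorem \ref{t:main}}\label{s:summary}

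\subsection{The centroid decomposition}\label{s:cells}
Let $P$ have its centroid at the origin. Given an $m$-chain $F_m\subset\dots\subset F_d$, let $g_k$ be the centroid of $F_k$. We call
$$S:=\conv(F_m,g_{m+1},\dots,g_d)$$
a \emph{cell} of $P$. The cells are $d$-simplices with the common vertex $g_d=0$. They form a triangulation of $P$, obtained by coning over the boundaries of the faces in order of increasing dimension.

The cells of $\Pi$ are all congruent. We fix one of them, $S^*$, with chain $(F_k^*)$ and centroids $g_k^*$. The vector $g^*_{k-1}-g^*_k$ is orthogonal to $F^*_{k-1}$, and its length is the inradius $r_k$ of $F_k^*$. We may therefore choose an orthonormal basis $e_1,\dots,e_d$ such that $F_k^*$ is parallel to $\R^k:=\operatorname{span}(e_1,\dots,e_k)$ for $k\ge m$, and
$$g^*_{k-1}-g^*_k=r_ke_k\qquad(m<k\le d).$$
We denote by $\langle f\rangle$ the mean value of $f$ on $S^*$, and we introduce the space of quadratic forms
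$$\V:=\operatorname{span}\{x_1^2+\dots+x_m^2,\ x_{m+1}^2,\ \dots,\ x_d^2\}.$$

Now pick a cell $S$ of $P$ at random, with probability $|S|/|P|$, and pick uniformly a bijection from the vertices of $F_m^*$ to those of $F_m$. Let $A$ be the linear map which extends this bijection and sends each $g_k^*$ to $g_k$, so that $AS^*=S$. We write $\E$ for the expectation with respect to these choices. We prove (see Section \ref{s:proof1}):

\begin{theorem}\label{t:cells}
The quadratic form $q_P(x):=\E|Ax|^2-|x|^2$ belongs to $\V$, and
$$\langle q_P\rangle=I(P)-I(\Pi).$$
\end{theorem}

\subsection{A Gaussian formula for the numbers of chains}\label{s:gauss}
For $m<k\le d$, let $K_k\subset\R^k$ be the convex cone generated by
$$\conv(F_m^*,g^*_{m+1},\dots,g^*_{k-1})-g_k^*,$$
and set
$$C_k:=K_k\times\R^{d-k}\quad(m<k\le d),\qquad C_m:=\R^d.$$
Let $\gamma$ be the standard Gaussian measure on $\R^d$, and let
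$$\langle f\rangle_k:=\frac1{\gamma(C_k)}\int_{C_k}f\,d\gamma .$$
We prove (see Section \ref{s:proof1}):

\begin{theorem}\label{t:gauss}
For every $k=m,\dots,d$,
\begin{equation}\label{f:gauss}
\frac{N_k(P)}{N_k(\Pi)}=\frac{|P|}{|\Pi|}\ \E\Big\langle \exp\Big(-\frac{|Ax|^2-|x|^2}2\Big)\Big\rangle_k .
\end{equation}
\end{theorem}

\subsection{A positivity property of regular polytopes}\label{s:positive}
The last ingredient involves only $\Pi$. We prove (see Section \ref{s:proof2}):

\begin{theorem}\label{t:positive}
There exist $c_m,\dots,c_d>0$ such that
\begin{equation}\label{f:mixture}
\langle q\rangle=\sum_{k=m}^d c_k\langle q\rangle_k\qquad\forall q\in\V .
\end{equation}
\end{theorem}

\subsection{Conclusion}
Both sides of \eqref{f:main} are invariant under affine maps of $P$. Thus we may assume that $P$ has its centroid at the origin, that $J(P)=L_P^2$, and that $I(P)=I(\Pi)$. Then
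\begin{equation}\label{f:normal}
\Big(\frac{L_\Pi}{L_P}\Big)^d=\frac{|P|}{|\Pi|}\,.
\end{equation}
By Theorem \ref{t:gauss} and Jensen's inequality,
\begin{equation}\label{f:jensen}
\log\frac{N_k(P)}{N_k(\Pi)}\ge\log\frac{|P|}{|\Pi|}-\frac12\langle q_P\rangle_k\qquad(m\le k\le d).
\end{equation}
Set $\theta_k:=c_k/(c_m+\dots+c_d)>0$. By Theorems \ref{t:cells} and \ref{t:positive},
$$\sum_{k=m}^dc_k\langle q_P\rangle_k=\langle q_P\rangle=0.$$
We multiply \eqref{f:jensen} by $\theta_k$ and sum over $k$. Since $N_d(P)=N_d(\Pi)=1$, in view of \eqref{f:normal} we obtain \eqref{f:main}.

Equality clearly holds for the affine images of $\Pi$. Conversely, assume that equality holds. Then \eqref{f:jensen} is an equality for $k=m$, so $|Ax|^2-|x|^2$ is independent of $x\in\R^d$. Hence every possible value of $A$ is an orthogonal map.

Consider two cells of $P$ with a common facet. The corresponding maps $A$ and $A'$ can be chosen so that they agree on a facet of $S^*$ through the origin. Then $A'=A\sigma$, where $\sigma$ is the reflection in that facet. This reflection is a symmetry of $\Pi$, because $S^*$ is a union of simplices of the barycentric subdivision of $\Pi$. Therefore $A'\Pi=A\Pi$. Changing the bijection between the vertices does not change $A\Pi$ either, since every permutation of the vertices of $F_m^*$ is induced by a symmetry of $\Pi$ fixing all the $g_k^*$. As any two cells are joined by a sequence of adjacent ones, $\Pi':=A\Pi$ does not depend on $A$. Every cell of $P$ is a cell of $\Pi'$, and the cones over the cells of $P$ cover $\R^d$. Hence $P=\Pi'$, which proves Theorem \ref{t:main}.

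\smallskip
To deduce Corollary \ref{c:main}, we check that $N_k(P)\le N_k(\Pi)$ for every $k$. This is clear in cases (i) and (iv). In case (ii), a polyhedron with $f$ faces has at most $3f-6$ edges, so $N_2(P)=f$ and $N_1(P)\le6f-12$, with equality for $\Pi$. In case (iii), the boundary of a polyhedron with $v$ vertices can be cut into $2v-4$ triangles. In case (v), $N_k(P)$ is $(d-k)!$ times the number of $k$-faces. Thus
$$J(P)\ge L_P^2\ge L_\Pi^2=J(\Pi).$$
If $J(P)=J(\Pi)$, then $P$ is an affine image of $\Pi$ with a scalar inertia matrix, and so it is similar to $\Pi$.\qed

\section{Proofs of Theorems \ref{t:cells} and \ref{t:gauss}}\label{s:proof1}

\begin{proof}[Proof of Theorem \ref{t:cells}]
For $m<k\le d$, let $h_k$ be the distance from $g_k$ to the affine hull of $F_{k-1}$, and let $|F_k|$ denote the $k$-dimensional volume of $F_k$. We have $|S|=|F_m|\prod_{k>m}(h_k/k)$, and therefore
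$$\frac{|S|}{|P|}=\prod_{k=m+1}^d\frac{h_k|F_{k-1}|}{k\,|F_k|}\,.$$
The $k$-th factor is the fraction of $F_k$ occupied by the pyramid $\conv(g_k,F_{k-1})$. So the random chain can be generated downwards: once $F_d,\dots,F_k$ are known, $F_{k-1}$ is chosen with probability proportional to the volume of its pyramid.

This pyramid has centroid $g_k+\frac k{k+1}(g_{k-1}-g_k)$, and the pyramids partition $F_k$, whose centroid is $g_k$. Since $Ae_k=(g_{k-1}-g_k)/r_k$, we infer that
\begin{equation}\label{f:mart}
\E\,[\,Ae_k\mid F_k,\dots,F_d\,]=0\qquad(m<k\le d).
\end{equation}
Moreover, given the cell, the image of each vertex of $F_m^*$ is uniformly distributed among the vertices of $F_m$. Hence
\begin{equation}\label{f:mart2}
\E\,[\,A\xi\mid F_m,\dots,F_d\,]=0\qquad\forall\xi\in\R^m .
\end{equation}
For $k>m$, the vector $Ae_k$ is determined by $F_{k-1}$ and $F_k$. Thus \eqref{f:mart} and \eqref{f:mart2} give $\E(Ae_j\cdot Ae_k)=0$ whenever $j<k$ and $k>m$.

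Finally, the restriction of $\E|Ax|^2$ to $\R^m$ is invariant under the symmetry group of the regular simplex $F_m^*$. This group acts irreducibly, so the restriction is a multiple of $x_1^2+\dots+x_m^2$. This proves that $q_P\in\V$.

The mean value of $|x|^2$ on $S$ is $\langle|Ax|^2\rangle$. Hence $I(P)=\E\langle|Ax|^2\rangle$, while $I(\Pi)=\langle|x|^2\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gauss}]
The cone $AC_k$ depends only on the cell $S$. We claim that
\begin{equation}\label{f:count}
\sum_S\gamma(AC_k)=N_k(P).
\end{equation}
For $k=m$, each term equals $1$. For $k>m$, fix a $k$-chain and consider the cells whose chains extend it. The subspace $W:=\operatorname{span}(Ae_{k+1},\dots,Ae_d)$ is the same for all of them, and it is a complement of the linear space parallel to $F_k$. The cones $AK_k$ tile the latter space, since $g_k$ lies in the relative interior of $F_k$. So the cones $AC_k=AK_k+W$ tile $\R^d$, and their Gaussian measures add up to $1$. Summing over the $k$-chains yields \eqref{f:count}.

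A change of variables gives
$$\gamma(AC_k)=\frac{|S|}{|S^*|}\,\gamma(C_k)\Big\langle\exp\Big(-\frac{|Ax|^2-|x|^2}2\Big)\Big\rangle_k ,$$
and \eqref{f:count} becomes
$$N_k(P)=\frac{|P|}{|S^*|}\,\gamma(C_k)\ \E\Big\langle\exp\Big(-\frac{|Ax|^2-|x|^2}2\Big)\Big\rangle_k .$$
When $P=\Pi$ the map $A$ is orthogonal, so $N_k(\Pi)=\gamma(C_k)|\Pi|/|S^*|$. Taking the quotient proves \eqref{f:gauss}.
\end{proof}

\section{Proof of Theorem \ref{t:positive}}\label{s:proof2}

We first determine the coefficients, and then check their signs.

\medskip
\underline{Step 1} (A triangular system).
The forms $q_m:=x_1^2+\dots+x_m^2$ and
$$q_k:=k\,x_k^2-(x_1^2+\dots+x_k^2)\qquad(m<k\le d)$$
are a basis of $\V$. For $k>m$, let
$$B_k:=\{p\in\R^{k-1}:(p,1)\in K_k\}.$$
The face $F_k^*$ is a regular polytope other than a simplex, so the ratio of its circumradius to its inradius is at most $\sqrt k$. Indeed, the square of this ratio is $\cos^{-2}(\pi/n)$ for the $n$-gon, $k$ for the cube and the cross-polytope, and at most $2$ for the five exceptional polytopes \cite{Co}. It follows that
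\begin{equation}\label{f:qpos}
q_k(p,1)=k-1-|p|^2>0\qquad\text{in the interior of }B_k ,
\end{equation}
and hence $\langle q_k\rangle_k>0$. Also $\langle q_m\rangle_m=m$.

Conditioning a Gaussian vector on a cone does not change the law of its length. Thus $\langle x_1^2+\dots+x_k^2\rangle_k=k$ and $\langle x_j^2\rangle_k=1$ for $j>k$, so that $\langle q_j\rangle_k=0$ for $j>k$. Therefore \eqref{f:mixture} is the triangular system
\begin{equation}\label{f:system}
\langle q_j\rangle=\sum_{k=j}^dc_k\langle q_j\rangle_k\qquad(m\le j\le d),
\end{equation}
which has a unique solution. By \eqref{f:qpos}, $c_d>0$. Setting
$$\Lambda_k(q):=\langle q\rangle-\sum_{l=k}^dc_l\langle q\rangle_l ,$$
we have $\Lambda_k(q_k)=0$, and $c_{k-1}$ has the sign of $\Lambda_k(q_{k-1})$.

\medskip
\underline{Step 2} (The last coefficient).
Let us show that $c_m>0$ as soon as $c_{m+1},\dots,c_d>0$.

Put $G_k(z):=(1+z)^{-(k+2)/2}$. Let $k>m$, and let $q$ be a quadratic form in $x_1,\dots,x_k$. Integrating along rays, we get
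$$\langle q\rangle_k=b_k\int_{B_k}q(p,1)\,G_k(|p|^2)\,dp$$
for a constant $b_k>0$. Likewise, for every quadratic form $q$, we have $\langle q\rangle=w_d\int_{B_d}q(p,1)\,dp$ for a constant $w_d>0$.

For $k\ge m+2$, the set $B_k$ is the pyramid
$$B_k=\{t(p',1):0\le t\le\rho_k,\ p'\in B_{k-1}\},\qquad\rho_k:=r_{k-1}/r_k .$$
By downward induction on $k>m$, every quadratic form $q$ in $x_1,\dots,x_k$ then satisfies
\begin{equation}\label{f:profile}
\Lambda_k(q)=\int_{B_k}q(p,1)\,D_k(|p|^2)\,dp ,
\end{equation}
where
\begin{equation}\label{f:rec}
D_k:=w_k-c_kb_kG_k,\qquad w_{k-1}(z):=\int_0^{\rho_k}D_k\big(t^2(1+z)\big)\,t^k\,dt .
\end{equation}
If $c_{m+1},\dots,c_d>0$, formulas \eqref{f:rec} show that all the $D_k$ are strictly increasing.

Write $D:=D_{m+1}(|p|^2)$ and $B:=B_{m+1}$. The equality $\Lambda_{m+1}(q_{m+1})=0$ reads $\int_B(m-|p|^2)D=0$. By \eqref{f:qpos}, $D_{m+1}$ must change sign at some $z_0\in(0,m)$. Hence
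$$(m-z_0)\int_BD=\int_B(|p|^2-z_0)D>0 ,$$
and so
$$\Lambda_{m+1}(q_m)=\int_B|p|^2D=m\int_BD>0 .$$
Thus $c_m>0$. In particular, the theorem is proved when $m=d-1$.

\medskip
\underline{Step 3} (Cubes).
Let $\Pi=[-1,1]^d$, so that $m=1$ and
$$S^*=\{|x_1|\le x_2\le\dots\le x_d\le1\},\qquad K_k=\{|x_1|\le x_2\le\dots\le x_k\}.$$
Let $U_{j:k}$ be the $j$-th smallest of $k$ independent uniform variables in $(0,1)$; in this step $\E$ refers to such variables. Let $\zeta:[0,1)\to[0,\infty)$ be the quantile function of the absolute value of a standard Gaussian variable.

On $S^*$, the vector $(|x_1|,x_2,\dots,x_d)$ has the law of $(U_{j:d})_j$. Under $\gamma$ conditioned on $C_k$, the vector $(|x_1|,x_2,\dots,x_k)$ has the law of $(\zeta(U_{j:k}))_j$. Given $U_{j:k}=u$, the $j-1$ smaller variables are distributed as an ordered sample of independent uniform variables in $(0,u)$. Therefore, for $2\le j\le k$,
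$$\langle q_j\rangle=(j-1)\,\E\big[\tfrac23U_{j:d}^2\big],\qquad\langle q_j\rangle_k=(j-1)\,\E\big[\chi(U_{j:k})\big],$$
where
$$\chi(u):=\zeta(u)^2-\frac1u\int_0^u\zeta^2 .$$

We claim that there is a finite positive measure $\eta\ne0$ on $(0,1)$ such that
\begin{equation}\label{f:renewal}
\int_{(u,1)}\chi(u/v)\,d\eta(v)=\tfrac23u^2\qquad\text{for a.e. }u\in(0,1).
\end{equation}
An integration by parts gives
$$\frac{\chi(u)}{u^2}=2\int_0^1s^2\,\frac{\zeta(us)}{us}\,\zeta'(us)\,ds .$$
The function $\zeta$ is convex and increasing, with $\zeta(0)=0$, so this quotient is positive and increasing in $u$. Moreover $\zeta^2-1\le\chi\le\zeta^2$. Hence $\phi(t):=e^{2t}\chi(e^{-t})$ is positive and decreasing on $(0,\infty)$, is integrable near $0$, and satisfies $\phi(0^+)=+\infty$. Consequently
$$f(\lambda):=\lambda\int_0^\infty e^{-\lambda t}\phi(t)\,dt=\phi(\infty)+\int_0^\infty(1-e^{-\lambda t})\,(-d\phi(t))$$
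is a Bernstein function, and $f(\infty)=+\infty$.

The reciprocal of a nonzero Bernstein function is completely monotone, and is therefore the Laplace transform of a positive measure on $[0,\infty)$ \cite[Chapters 1 and 3]{SSV}. Let $\mu$ be this measure for $1/f$. It has no atom at $0$, since $f(\infty)=+\infty$. The convolution $\phi*\mu$ has Laplace transform $1/\lambda$, so it equals $1$ almost everywhere. Multiplying this identity by $\frac23e^{-2t}$ gives \eqref{f:renewal}, with $u=e^{-t}$ and with $\eta$ the image of $\frac23e^{-2s}d\mu(s)$ under $s\mapsto e^{-s}$.

Now fix $v\in(0,1)$. Among $d$ independent uniform variables, exactly $k$ fall below $v$ with probability $\binom dkv^k(1-v)^{d-k}$. In that event, after division by $v$, they are independent and uniform in $(0,1)$. Thus
$$\E\big[\chi(U_{j:d}/v)\,\mathbf 1_{\{U_{j:d}<v\}}\big]=\sum_{k=j}^d\binom dkv^k(1-v)^{d-k}\,\E\big[\chi(U_{j:k})\big].$$
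Integrating with respect to $\eta$ and using \eqref{f:renewal}, we find that the equations \eqref{f:system} with $j\ge2$ are solved by
$$c_k=\binom dk\int_{(0,1)}v^k(1-v)^{d-k}\,d\eta(v)>0\qquad(2\le k\le d).$$
By Step 2, also $c_1>0$.

\medskip
\underline{Step 4} (The coefficient $c_{d-1}$ for the dodecahedron, the $24$-cell and the $120$-cell).
Write $z=|p|^2$. Let $\nu$ and $\nu'$ be the probability measures on $B_d$ with densities proportional to $d-1-z$ and to $q_{d-1}(p)$, respectively. Both densities are nonnegative by \eqref{f:qpos}. Since $D_d=w_d-c_db_dG_d$ and $\int D_d\,d\nu=0$, formula \eqref{f:profile} shows that $c_{d-1}>0$ if and only if
\begin{equation}\label{f:test}
\int G_d(z)\,d\nu'<\int G_d(z)\,d\nu .
\end{equation}
Set
$$\bar z:=\int z\,d\nu,\qquad a_1:=\int z\,d\nu',\qquad a_2:=\int z^2\,d\nu' .$$
By convexity, the right-hand side of \eqref{f:test} is at least $G_d(\bar z)$. Since $G_d'''<0$, the function $G_d$ lies, on $[0,\infty)$, below the quadratic polynomial which agrees with it at $0$, and to first order at $a_2/a_1$. Hence the left-hand side of \eqref{f:test} is at most
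$$M:=1-\frac{a_1^2}{a_2}+\frac{a_1^2}{a_2}\,G_d\Big(\frac{a_2}{a_1}\Big).$$
It remains to compute some integrals of polynomials. Decimals are rounded to the last digit shown.

\smallskip
\noindent\emph{The dodecahedron.} Here $B_3$ is the triangle with vertices $(0,0)$ and $(\pm\beta,\alpha)$, where
$$\alpha^2=\frac{3-\sqrt5}2,\qquad\beta^2=(5-2\sqrt5)\,\alpha^2 ,$$
and $q_2=p_2^2-p_1^2$. The mean on $B_3$ of a homogeneous polynomial of degree $j$ is $\frac2{j+2}$ times its mean on the side $p_2=\alpha$. The means of $z,z^2,z^3$ are thus
$$0.224587,\qquad0.068457,\qquad0.023908,$$
and those of $q_2,zq_2,z^2q_2$ are
$$0.157379,\qquad0.045922,\qquad0.015314 .$$
For later use we record that $\int(1+z)\,d\nu=1.21444$ and $\int(1+z)^2\,d\nu=1.49253$.

\smallskip
\noindent\emph{The $24$-cell.} In suitable orthonormal coordinates,
$$B_4=\{p_i\ge0,\ p_1+p_2+p_3\le1\},\qquad q_3=2(p_1p_2+p_2p_3+p_3p_1).$$
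The mean of $p_1^ip_2^jp_3^l$ is $6\,i!\,j!\,l!/(3+i+j+l)!$. So the means of $z,z^2$ are $\frac3{10},\frac4{35}$, and those of $q_3,zq_3,z^2q_3$ are $\frac3{10},\frac1{10},\frac4{105}$.

\smallskip
\noindent\emph{The $120$-cell.} Here $B_4=\{t(p',1):0\le t\le\rho,\ p'\in B_3\}$, where $B_3$ is the triangle above and $\rho^2=\tan^2\frac\pi{10}=1-\frac2{\sqrt5}$. We have $z=t^2(1+|p'|^2)$ and $q_3=t^2(2-|p'|^2)$. Hence the means of $z$ and $z^2$ on $B_4$ are $\frac35\rho^2\cdot1.22459$ and $\frac37\rho^4\cdot1.51763$, while
$$a_1=\tfrac57\rho^2\cdot1.21444,\qquad a_2=\tfrac59\rho^4\cdot1.49253 .$$

\smallskip
We obtain the following values.
$$
\begin{array}{l|ccc|cc}
&\bar z&a_1&a_2&M&G_d(\bar z)\\ \hline
\text{dodecahedron}&0.2144&0.2918&0.0973&<0.56&>0.61\\
24\text{-cell}&55/189&1/3&8/63&<0.458&>0.464\\
120\text{-cell}&0.0771&0.0916&0.00924&<0.78&>0.79
\end{array}
$$
Thus \eqref{f:test} holds in the three cases. Together with Step 2, this completes the proof for the dodecahedron and the $24$-cell.

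\medskip
\underline{Step 5} (The coefficient $c_2$ for the $120$-cell).
We know that $c_4,c_3>0$. Let $\nu,\nu'$ now be the measures on $B_3$ associated with the dodecahedron in Step 4, and let $\bar z,a_1,a_2$ be the values in the first row of the table. By \eqref{f:profile}, $\int D_3\,d\nu=0$, and $c_2$ has the sign of
\begin{equation}\label{f:last}
\int D_3\,d\nu'=\int w_3\,d(\nu'-\nu)+c_3b_3\int G_3\,d(\nu-\nu').
\end{equation}
The last term is positive, by \eqref{f:test} for the dodecahedron. On the other hand, by \eqref{f:rec},
$$w_3(z)=\text{const}-c_4b_4\int_0^\rho\frac{t^4}{(1+t^2)^3}\,(1+\varepsilon_tz)^{-3}\,dt,\qquad\varepsilon_t:=\frac{t^2}{1+t^2}<\frac1{10}\,.$$
Using $1-3y\le(1+y)^{-3}\le1-3y+6y^2$ for $y\ge0$, we get, for $0<\varepsilon<\frac1{10}$,
$$\int(1+\varepsilon z)^{-3}\,d(\nu-\nu')\ge3\varepsilon(a_1-\bar z)-6\varepsilon^2a_2\ge\varepsilon\,(0.23-0.06)>0 .$$
So the first term on the right-hand side of \eqref{f:last} is positive as well. Hence $c_2>0$, and Step 2 gives $c_1>0$. All the regular polytopes have now been treated.\qed

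\end{document}
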